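\documentclass[11pt,a4paper]{amsart}

\usepackage{amssymb, amsmath, amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{hypothesis}{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ft}{\mathfrak t}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Specan}{Specan}
\numberwithin{equation}{section}

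\title[Algebraic models for analytic singularities]{Algebraic models for analytic singularities: proper maps and the case of compact spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper is concerned with the algebraization problem for non-isolated singularities. We show that, near each point of its source, a proper holomorphic map is isomorphic over its target to a projective one. We then turn to compact complex spaces, K\"ahler or not. We prove that they are locally algebraic, together with any finite collection of subspaces, coherent sheaves and maps to projective spaces. Thus a singularity occurs on a compact complex space if and only if it is algebraic.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{intro}

A basic question about a germ of complex space is whether it is algebraic, that is, biholomorphic to a germ of a scheme of finite type over $\C$. When it is, the local results of algebraic geometry apply to it, including those whose proofs go through projective geometry.\smallskip

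For isolated singularities the answer is always positive, by the work of Samuel \cite{Samuel}, Tougeron \cite{Tougeron} and Artin \cite{Artin69}. Elkik \cite{Elkik} extended this to their deformations. For non-isolated ones, Whitney \cite{Whitney} found a counterexample: a surface whose transverse type along a line of singular points has two moduli, tied by a transcendental relation. What remains true for all germs is Mostowski's theorem that an analytic set is locally \emph{homeomorphic} to an algebraic one \cite{Mostowski}; see \cite{BPR} for functions.\smallskip

Here we ask whether a non-algebraic singularity can lie on a \emph{compact} complex space. The question arises in the birational geometry of K\"ahler spaces, where local algebraicity has been used as an additional assumption, cf. \cite[Theorem C and Section 2]{CGGN}. Besides spaces with isolated singularities, the assumption is known to hold for spaces with quotient singularities \cite{Cartan}, for Moishezon spaces \cite{Artin70}, and for spaces with a locally trivial algebraic approximation. The last class contains the klt K\"ahler spaces with trivial first Chern class \cite{BGL} and, by the recent preprint \cite{Minimal}, the minimal K\"ahler varieties with canonical singularities. We know of no earlier result for arbitrary compact spaces, even K\"ahler ones.\smallskip

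We prove two things.

\begin{itemize}
\item If $f:X\to S$ is a proper holomorphic map, then every point of $X$ has a neighborhood which is isomorphic over $S$ to an open subset of a closed subspace of $S'\times\PP^N$, with $S'$ open in $S$ (Corollary \ref{proper}).
\item Every compact complex space is locally algebraic (Theorem \ref{compact}). The local models can be chosen so that finitely many given subspaces, coherent sheaves and maps to projective spaces become algebraic at the same time (Theorem \ref{data} and Corollary \ref{subspaces}).
\end{itemize}

No K\"ahler, flatness or reducedness assumption is made.\smallskip

Let us describe the method. The germ is cut out by analytic functions satisfying some polynomial identities. By the theorems of P{\l}oski \cite{Ploski} and Popescu \cite{Popescu}, it is a fiber of a family whose total space is algebraic and in which these identities persist. If the family is trivial, the germ is algebraic. This scheme is Mostowski's, who chooses the identities so as to get topological triviality. We need analytic triviality, and we obtain it from two separate arguments.

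\begin{itemize}
\item At the general point of a component, we cut $X$ by slices of complementary dimension. A slice is a finite-dimensional algebra. Properness forces the set of \emph{all} slices to be algebraic, and a deformation which respects the equations of this set is trivial.
\item At the remaining points, we use a finite determinacy argument. A deformation which is trivial at general points, and which is constant on a large infinitesimal neighborhood of a suitable nowhere dense set $Z$, is trivial.
\end{itemize}

The second argument is a variant of determinacy along an ideal, as in \cite{Tougeron}, \cite{Elkik} and \cite{CS}. In the first one, we use jets to map a compact space to a projective one, a device familiar from \cite{Campana} and \cite{Fujiki82}. The infinitesimal neighborhoods of $Z$ are again proper over the base and have smaller dimension, so we can argue by induction. For this reason non-reduced spaces are essential, even if one only cares about normal ones.\smallskip

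The general result is Theorem \ref{main}, which concludes section \ref{existence}. It is proved simultaneously over an analytic base and over an algebraic one. In section \ref{examples} we compare it with the classical cases. Section \ref{compactsection} contains the applications to compact spaces.

\section{Existence of local algebraic models}
\label{existence}

\subsection{Setting}
\label{setting}

Complex spaces are Hausdorff and second countable, and may be non-reduced. A property holds at the \emph{general} point if it holds outside a nowhere dense closed analytic subset.\smallskip

By a \emph{base} we mean a complex manifold $S$ of dimension $p\geq 0$, with a subring $R_s\subset\cO_{S,s}$ for each $s\in S$, of one of the following two types.
\begin{description}
\item[(B1)] $S$ is an open subset of $\C^p$ and $R_s=\cO_{S,s}$.
\item[(B2)] $S=\PP^p$ and $R_s$ is the ring of rational functions regular at $s$.
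\end{description}
Fix a holomorphic map $f:X\to S$ and a point $x\in X$. Put $s=f(x)$ and $R=R_s$, and let $u=(u_1,\dots,u_p)$ be affine coordinates centered at $s$. We also write $u$ for their pullback to any space over $S$. In both cases $R$ is an excellent local ring with completion $\C[[u]]$, and it is stable under the derivations $\partial/\partial u_i$.

Let $V$ be a scheme of finite type over $R$ and $v$ a closed point of its closed fiber. Reading the equations of $V$ as holomorphic ones, we get a germ $(V^{\mathrm{an}},v)$ over $(S,s)$.

\begin{definition}
The germ $(X,x)$ is \emph{algebraic over $R$} if it is isomorphic over $S$ to such a germ $(V^{\mathrm{an}},v)$. When $p=0$ we just call it \emph{algebraic}, and we call $X$ \emph{locally algebraic} if all its germs are algebraic.
\end{definition}

Let $z$ be the coordinates on $\C^N$ and put $\cO_N=\cO_{S\times\C^N,(s,0)}$. Let $\cN_N\subset\cO_N$ be the henselization of $R[z]$ at the origin. Its elements will be called \emph{Nash functions}. Finitely many of them are always regular on a common \'etale neighborhood of the origin. Hence a germ defined by Nash functions is algebraic over $R$.\smallskip

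A \emph{deformation} of a germ $(X,y)$ is a germ $(\cX,y)$ over $S$, with a flat map $t:(\cX,y)\to(\C^M,0)$ and an identification over $S$ of its special fiber with $(X,y)$. No flatness over $S$ is required. It is \emph{trivial} if it is isomorphic to $(X,y)\times(\C^M,0)$ over $S\times\C^M$, by a map inducing the identity on $X$. We shall use the following standard facts, see \cite{GLS}. Flatness is an open condition. It is equivalent to the lifting of the relations among the equations of $X$. A morphism of deformations which is the identity on the special fiber is an isomorphism.

Embed $X$ locally in $S\times\C^N$ over $S$, with ideal sheaf $\mathcal J$. The cokernel of
\begin{equation}
\label{T1}
\cO_X^N\longrightarrow\mathcal Hom(\mathcal J,\cO_X),\qquad
\xi\longmapsto\Big(g\mapsto\sum_i\xi_i\frac{\partial g}{\partial z_i}\Big)
\end{equation}
does not depend on the embedding. It is the coherent sheaf $\cT^1=\cT^1_{X/S}$ of first order deformations, cf. \cite{Palamodov}. It vanishes wherever $X$ is a manifold and $f$ is a submersion.

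\begin{hypothesis}\hfill
\begin{description}
\item[(H)] The restriction of $f$ to $\Supp\cT^1$ is proper.
\end{description}
\end{hypothesis}

Of course (H) holds if $f$ is proper.

Let $\fn$ be the nilradical of $\cO_X$. Let $X^\circ$ be the set of points where $X_{\mathrm{red}}$ is smooth and all the sheaves
$$
\fn^i/\fn^{i+1}\qquad\text{and}\qquad\fn^i\cT^1/\fn^{i+1}\cT^1\qquad(i\geq0)
$$
are locally free over $X_{\mathrm{red}}$. Locally only finitely many of these sheaves are non-zero. So the complement of $X^\circ$ is a nowhere dense closed analytic set. Put
\begin{equation}
\label{Z}
Z=\Supp\cT^1\setminus X^\circ .
\end{equation}
Let $\cI$ be the ideal sheaf of the set $Z$, and let $Z_k\subset X$ be the closed subspace defined by $\cI^k$.

\begin{remark}
\label{support}
On $X^\circ$, the sheaf $\cT^1$ is locally an iterated extension of vector bundles on a manifold. Hence a local section of $\cT^1$ whose support is nowhere dense in $X$ is supported in $Z$.
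\end{remark}

\subsection{Nash families}
\label{nash}

We gather here what is needed about Nash functions.

\begin{lemma}
\label{coordinates}
Let $L\subset\cO_N$ be an ideal defining a germ which is algebraic over $R$. Then $L$ is generated by Nash functions in a suitable coordinate system $(u,z')$.
\end{lemma}

\begin{proof}
Write $B=\cO_N/L\simeq\cO_{V^{\mathrm{an}},v}$. Choose $b_i\in\cO_{V,v}$ congruent to $z_i$ modulo $\fm_B^2$. Lift it to $z'_i\in\cO_N$ with $z_i'-z_i$ of order at least two. Then $(u,z')$ is a coordinate system, and we form $\cN_N$ with it.

The functions $b_i$ define a morphism from a neighborhood of $v$ to the affine space over $R$. It is unramified at $v$, with trivial residue extension. Hence the induced map from $\cN_N$ to the henselization of $\cO_{V,v}$ is onto. Let $L'$ be its kernel. The surjection $\cO_N/L'\cO_N\to B$ is bijective after completion, so $L=L'\cO_N$.
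\end{proof}

The next lemma is a form of P{\l}oski's theorem \cite{Ploski}. We deduce it from Popescu's theorem \cite{Popescu}: if $A\to A'$ is a regular morphism of noetherian rings, then any $A$-morphism from a finitely generated $A$-algebra to $A'$ factors through a smooth $A$-algebra.

\begin{lemma}
\label{ploski}
Consider a finite system of polynomial equations with coefficients in $\cN_N$, and a solution $a$ with entries in $\cO_N$. Then there exist $M\geq0$, a solution $\tilde a(u,z,w)$ with entries in $\cN_{N+M}$, and $\omega\in\cO_N^M$ vanishing at the origin, such that
$$
a(u,z)=\tilde a(u,z,\omega(u,z)).
$$
\end{lemma}

\begin{proof}
The ring $\cN_N$ is excellent and has the same completion as $\cO_N$. So $\cN_N\to\cO_N$ is regular, and $a$ comes from a solution in a smooth $\cN_N$-algebra $C$ through a map $C\to\cO_N$. The preimage of the maximal ideal of $\cO_N$ is a maximal ideal of $C$ with residue field $\C$. Choose \'etale coordinates $w_1,\dots,w_M$ over $\cN_N$ centered at this point. They identify the henselization of $C$ with $\cN_{N+M}$. Take for $\omega$ the image of $w$ in $\cO_N$.
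\end{proof}

\begin{lemma}
\label{cancel}
If $(X,x)\times(\C^M,0)$ is algebraic over $R$, then so is $(X,x)$.
\end{lemma}

\begin{proof}
Let $(V,v)$ be a model of the product and let $t_i$ be the coordinates of $\C^M$. Choose $\tau_i\in\cO_{V,v}$ congruent to $t_i$ modulo the square of the maximal ideal. The germ $\{\tau=0\}$ is algebraic over $R$. By the implicit function theorem, it is the graph of a map $(X,x)\to(\C^M,0)$.
\end{proof}

\subsection{From generic triviality to triviality}
\label{determinacy}

Fix an embedding of $(X,x)$ in $(S\times\C^N,(s,0))$ over $S$. Write $\cO=\cO_N$ and $A=\cO_{X,x}=\cO/J$. Let $I=\cI_x\subset A$ and let $\tilde I$ be its preimage in $\cO$. The germ of $Z_k$ is defined by
$$
L_k=J+\tilde I^{\,k}.
$$
If $x\notin Z$, then $L_k=\cO$.

\begin{definition}
A deformation $\cX$ of $(X,x)$ is \emph{generically trivial} if the points $y\in X$ at which either $\cT^1_y=0$ or the deformation $(\cX,y)$ is trivial are dense in a neighborhood of $x$.
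\end{definition}

\begin{proposition}
\label{trivial}
There is an integer $k\geq1$ with the following property. Every generically trivial deformation of $(X,x)$ which is defined by an ideal $J_t\subset L_k\cO\{t\}$ is trivial.
\end{proposition}

\begin{proof}
We first choose $k$. Let $H=\Hom(J,A)$ and let $H_0\subset H$ be the image of \eqref{T1}. Let $H_1$ be the module of elements of $H$ whose class in $\cT^1_x=H/H_0$ is killed by a power of $I$. Then $I^eH_1\subset H_0$ for some $e$. Evaluation on generators of $J$ embeds $H$ in some $A^r$. By the Artin--Rees lemma, there is $c$ such that $H_1\cap I^kA^r\subset I^{k-c}H_1$ for all $k\geq c$. With $k=c+e+1$ we get
\begin{equation}
\label{AR}
\mu\in H_1,\quad\mu(J)\subset I^k\quad\Longrightarrow\quad\mu\in IH_0 .
\end{equation}

Now consider a deformation as in the statement. Put $\ft=(t_1,\dots,t_M)$. We show by induction on $j\geq1$ that, after a change of the coordinates $z$ depending on $(u,t)$, we have
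\begin{equation}
\label{step}
J_t+\ft^j=J\cO\{t\}+\ft^j\qquad\text{and}\qquad J_t\subset L_k\cO\{t\}.
\end{equation}
This holds for $j=1$. Assume it for $j$. Each $g\in J$ has a lift $\tilde g\in J_t$ of the form
$$
\tilde g\equiv g+\sum_{|\alpha|=j}t^\alpha g_\alpha\pmod{\ft^{j+1}},\qquad g_\alpha\in L_k .
$$
By flatness $J_t\cap\ft^j=\ft^jJ_t$. So the class $\mu_\alpha(g)$ of $g_\alpha$ in $A$ depends only on $g$. This defines $\mu_\alpha\in H$ with $\mu_\alpha(J)\subset I^k$. If all $\mu_\alpha$ vanish, then \eqref{step} holds for $j+1$.

We claim that $\mu_\alpha\in H_1$. Let $y$ be a point close to $x$ at which $\cX$ is trivial. Modulo $\ft^j$, the space $\cX$ is equal to the product. So a trivialization at $y$ induces an automorphism of the product modulo $\ft^j$. This automorphism is the identity modulo $\ft$. Hence it is the exponential of a derivation $\sum_{0<|\beta|<j}t^\beta D_\beta$, where the $D_\beta$ are derivations of $\cO_{X,y}$ over $S$. The same formula lifts it to the next order. After composing with the inverse of this lift, we have a trivialization modulo $\ft^{j+1}$ which is the identity modulo $\ft^j$. This means that each $\mu_\alpha$ lies in the image of \eqref{T1} at $y$.

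So the class of $\mu_\alpha$ is a section of $\cT^1$ whose germs vanish on a dense set. By Remark \ref{support}, it is supported in $Z$. The claim follows from the Nullstellensatz.

By \eqref{AR}, $\mu_\alpha$ is induced by a vector field $\xi_\alpha=\sum_i\xi_{\alpha i}\,\partial/\partial z_i$ with coefficients in $\tilde I$. We have $\xi_\alpha(\tilde I^{\,k})\subset\tilde I^{\,k}$. We also have $\xi_\alpha(J)\subset L_k$, because $\mu_\alpha(J)\subset I^k$. So the vector field $D=\sum t^\alpha\xi_\alpha$ preserves $L_k\cO\{t\}$. It vanishes at the origin, hence $\exp(-D)$ is an automorphism of $\cO\{t\}$ preserving this ideal. It is congruent to $1-D$ modulo $\ft^{j+1}$. Applying it to $J_t$ replaces each $\mu_\alpha$ with zero, and the induction is complete.

The $j$-th change of coordinates is the identity modulo $\ft^j$, so the composites converge $\ft$-adically. Let $\tilde g_i$ generate the original ideal $J_t$ and let $g_l$ generate $J$. We have obtained a formal solution $(\eta_\nu,m_{il})$ of the analytic equations
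$$
\tilde g_i\Big(u,\,z+\sum_\nu t_\nu\eta_\nu,\,t\Big)=\sum_l m_{il}\,g_l(u,z).
$$
By Artin's theorem \cite{Artin68}, a system of analytic equations with a formal solution has a convergent one. This gives a morphism of deformations $X\times\C^M\to\cX$ which is the identity on $X$, hence an isomorphism.
\end{proof}

\subsection{The space of slices}
\label{slices}

In this subsection and the next one, $Y$ is an irreducible component of $X_{\mathrm{red}}$ which contains $x$ and is \emph{proper over $S$}. Let $n=\dim Y$, and let $d$ be the sum of the ranks of the sheaves $\fn^i/\fn^{i+1}$ on $Y\cap X^\circ$.

Let $y\in Y\cap X^\circ$, and let $\varphi=(\varphi_1,\dots,\varphi_n)$ be elements of $\cO_{X,y}$ restricting to local coordinates on $Y$. The $\fn$-adic filtration shows that $\cO_{X,y}$ is free of rank $d$ over $\C\{\varphi-\varphi(y)\}$.

\begin{definition}
The local algebra $\cO_{X,y}/(\varphi-\varphi(y))$ is a \emph{slice} of $X$ at $y$. If $e=(e_1,\dots,e_d)$ are elements of $\cO_{X,y}$ inducing a basis of it, we call $(y,\varphi,e)$ a \emph{framed slice}.
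\end{definition}

In case (B2), we only consider points $y$ at which $u$ is holomorphic. A framed slice determines complex numbers $\gamma=(a_{ij}^l,b^l,c_i^l)$ through the following identities in the slice:
\begin{equation}
\label{constants}
e_ie_j=\sum_l a_{ij}^le_l,\qquad1=\sum_lb^le_l,\qquad u_i-u_i(y)=\sum_lc_i^le_l .
\end{equation}
Let $m$ be the number of these constants, and put
$$
\kappa(y,\varphi,e)=(f(y),\gamma)\in S\times\C^m .
$$

A slice has length $d$, so it is a quotient of the jet algebra $\cO_{X,y}/\fm_y^{d+1}$. Hence $\kappa$ depends only on the $d$-jets of $\varphi$ and $e$. The jet algebras are the fibers of a coherent sheaf of algebras $\mathcal P$ on $Y$. This is the structure sheaf of the $d$-th infinitesimal neighborhood, in $Y\times X$, of the graph of the inclusion $Y\to X$. Over the complement $Y^*\subset Y\cap X^\circ$ of a nowhere dense analytic subset of $Y$, it is a vector bundle $E$. Let $P$ be the total space of $E^{\oplus(n+d)}$. It is a connected manifold, and $\kappa$ is defined at its general point.

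\begin{proposition}
\label{Sigma}
There is a reduced irreducible closed subspace $\Sigma\subset S\times\C^m$ containing the image of $\kappa$, with the following properties.
\begin{enumerate}
\item On the complement $P^\circ$ of a nowhere dense analytic subset of $P$, the map $\kappa$ is a submersion to the smooth locus of $\Sigma$.
\item Over a neighborhood $S'$ of $s$, the ideal sheaf of $\Sigma$ is generated by finitely many polynomials $F_\nu(u,\gamma)\in R[\gamma]$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \cite{Rossi}, there is a proper modification $Y'\to Y$ on which the pullback of $\mathcal P$, divided by its torsion, is locally free. We may take $Y'$ normal and, after shrinking $Y^*$, isomorphic to $Y$ over $Y^*$. The torsion is an ideal, so $E$ extends to a bundle of augmented algebras on $Y'$. The jets of the $u_i$ are meromorphic sections of it. Let $\overline P$ be the projective completion of $E^{\oplus(n+d)}$ over $Y'$. It is irreducible and proper over $S$.

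In a local trivialization of $E$, the identities \eqref{constants}, taken modulo the ideal $(\varphi-\varphi(y))$, are linear systems. Their coefficients are meromorphic on $Y'$ and polynomial along the fibers. By Cramer's rule, the components of $\gamma$ are meromorphic functions on $\overline P$.

The closure of the graph of $\gamma$ in $\overline P\times\PP^m$ is therefore an irreducible analytic set, and it is proper over $S\times\PP^m$. By Remmert's theorem, its image $\overline\Sigma$ is an irreducible analytic set, whose dimension is the generic rank of $\kappa$. Put $\Sigma=\overline\Sigma\cap(S\times\C^m)$. This gives (1).

In case (B2), assertion (2) is Chow's theorem. In case (B1), it follows from the theorem of Grauert and Remmert \cite[Chapter IV]{BS}: a coherent sheaf on $S\times\PP^m$, twisted by a large power of $\cO(1)$, is generated by finitely many sections over $S'\times\PP^m$ when $S'$ is small. For an ideal sheaf, such sections are homogeneous polynomials with coefficients in $\cO(S')$.
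\end{proof}

\begin{remark}
This is the only place where properness is used, apart from passing it on in the induction.
\end{remark}

Denote by $(\lambda,\gamma)$ the points of $\Sigma$ lying over $S'$, with $\lambda\in S'\subset\C^p$. The \emph{universal slice} is the subspace $U\subset\Sigma\times\C^d$ of points $(\lambda,\gamma,\varepsilon)$ defined by
\begin{equation}
\label{E1}
\varepsilon_i\varepsilon_j=\sum_la_{ij}^l\varepsilon_l,\qquad1=\sum_lb^l\varepsilon_l .
\end{equation}
We view its germs as germs over $S$ by setting
\begin{equation}
\label{E2}
u_i=\lambda_i+\sum_lc_i^l\varepsilon_l .
\end{equation}
The equations $F_\nu(\lambda,\gamma)=0$ need not be polynomial in $\lambda$. We replace them with
\begin{equation}
\label{E3}
(\lambda-u)^\alpha=0\ \ (|\alpha|=d),\qquad
\sum_{|\alpha|<d}\frac1{\alpha!}\,\partial_u^\alpha F_\nu(u,\gamma)\,(\lambda-u)^\alpha=0 .
\end{equation}
Let $(E_Y)$ be the system formed by \eqref{E1}, \eqref{E2} and \eqref{E3}. It is a finite system of polynomial equations in $(\lambda,\gamma,\varepsilon)$, with coefficients in $R$. By Taylor's formula, a solution of $(E_Y)$ in the local ring of a germ over $S'$ defines a holomorphic map over $S$ from this germ to $U$.

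\subsection{Rigidity at general points}
\label{rigidity}

Let $Q$ be the vector space of tuples $q=(\varphi,e)$ of $n+d$ polynomials of degree at most $d$ in the ambient coordinates $(u,z)$. For $y\in Y^*$ close to $x$, taking jets maps $Q$ onto the fiber of $P$ at $y$. We say that $(y,q)$ is \emph{regular} if its image lies in $P^\circ$.

Assume that $(y,q)$ is regular. There is a unique retraction $r_q:(X,y)\to(Y,y)$ such that $\varphi\circ r_q=\varphi$. The components of $\gamma(r_q(\cdot),q)$ are functions of $\varphi$. They are the coefficients of $e_ie_j$, $1$ and $u_i-u_i\circ r_q$ in the basis $e$ of $\cO_{X,y}$ over $\C\{\varphi-\varphi(y)\}$. So we have a map over $S$
$$
\Phi_{y,q}=\big(\kappa(r_q(\cdot),q),\,e\big):(X,y)\longrightarrow U .
$$

\begin{proposition}
\label{rigid}
Let $(y,q)$ be regular and let $(\cX,y)$ be a deformation of $(X,y)$. If $\Phi_{y,q}$ extends to a map $(\cX,y)\to U$ over $S$, then the deformation is trivial.
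\end{proposition}

\begin{proof}
All spaces in this proof are germs. Let $\mathcal Q$ be the germ of $Y\times Q$ at $(y,q)$. By regularity, $\kappa:\mathcal Q\to\Sigma$ is a submersion between smooth germs. Writing $q'=(\varphi',e')$, consider the subspace
$$
\mathcal U=\{(y',q',x')\in\mathcal Q\times X\mid\varphi'(x')=\varphi'(y')\}.
$$
Its equations can be solved for $y'$, as $y'=r_{q'}(x')$. Hence $\mathcal U\simeq Q\times X$.

On the other hand, $\mathcal U\to\mathcal Q$ is a base change of the map $(q',x')\mapsto(q',\varphi'(x'))$. So $\cO_{\mathcal U}$ is free over $\cO_{\mathcal Q}$, with basis $e'(x')$. The identities \eqref{constants} hold in each fiber. Since $\mathcal Q$ is reduced, they hold in $\cO_{\mathcal U}$. We get a map
$$
\mathcal U\longrightarrow\mathcal Q\times_\Sigma U,
$$
and it is a map over $S$ when $\mathcal U$ is sent to $S$ through $X$. By \eqref{E1}, the local ring of the target is spanned over $\cO_{\mathcal Q}$ by the $\varepsilon_l$. These are sent to a basis, so the map is an isomorphism. As $\kappa$ is a submersion, $\mathcal U$ is isomorphic over $U$ to $U\times\C^h$ for some $h$.

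Now $\Phi_{y,q}$ is the composite of the inclusion $X=\{q\}\times X\subset\mathcal U$ with $\mathcal U\to U$. Extend the $h$ remaining components of this inclusion from $X$ to $\cX$ in any way. Together with the given extension of $\Phi_{y,q}$, they define a map $\cX\to\mathcal U$. Projecting to $X$, we obtain a retraction $\rho:\cX\to X$ over $S$. Then $(\rho,t):\cX\to X\times\C^M$ is the identity on the special fiber, so it is an isomorphism.
\end{proof}

The Nash family of Lemma \ref{ploski} is constructed at $x$, whereas Proposition \ref{rigid} applies at general points. To connect the two, we need the maps $\Phi_{y,q}$ to be meromorphic at $x$.

Let $\fp$ be a minimal prime of $A$ corresponding to a local branch $Y_\fp$ of $Y$ at $x$. An element of $A_\fp$ is a fraction whose denominator does not vanish identically on $Y_\fp$. It defines an element of $\cO_{X,y}$ for general $y\in Y_\fp$ close to $x$, and it is zero if and only if these elements are zero.

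\begin{proposition}
\label{meromorphic}
There exist $q\in Q$ and a solution of $(E_Y)$ in $A_\fp$ such that, for general $y\in Y_\fp$ close to $x$, the pair $(y,q)$ is regular and the solution induces $\Phi_{y,q}$.
\end{proposition}

\begin{proof}
Take an irreducible representative of $Y_\fp$, and a point $y_0\in Y_\fp\cap Y^*$ over which $P^\circ$ is not empty. Choose $q=(\varphi,e)$ general. Then $(y_0,q)$ is regular. Moreover $\varphi$ is finite on the germ $(Y_\fp,x)$, since its linear part at $x$ is general. As $Y_\fp\cap Y^*$ is connected, $(y,q)$ is regular for general $y\in Y_\fp$.

Let $K_0$ be the fraction field of $\C\{\varphi-\varphi(x)\}$. The ring $A_\fp$ is an artinian local $K_0$-algebra of length $d$, and its residue field is finite over $K_0$. By Hensel's lemma, it has a coefficient field $K$ containing $K_0$.

We claim that any $\theta\in K$ is, at general $y$, a function of $\varphi$. Consider its minimal polynomial over $K_0$. At general $y$, the coefficients belong to $\C\{\varphi-\varphi(y)\}$ and the discriminant does not vanish. So this polynomial has a root in $\C\{\varphi-\varphi(y)\}$ with value $\theta(y)$, and only one root in $\cO_{X,y}$ with that value. This proves the claim.

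In particular, a non-trivial linear relation among the $e_l$ over $K$ would give one over $\C\{\varphi-\varphi(y)\}$ at general $y$, which is impossible. So $e$ is a basis of $A_\fp$ over $K$. Let $\lambda_i\in K$ have the same residue class as $u_i$. Put $\varepsilon=e$, and define $\gamma\in K^m$ by \eqref{E1} and \eqref{E2}.

By the claim, at general $y$ we have $\lambda=u\circ r_q$, and $\gamma$ consists of functions of $\varphi$. Since $e$ is a basis there, $(\lambda,\gamma,\varepsilon)$ is equal to $\Phi_{y,q}$. The first equations in \eqref{E3} hold because $(\fp A_\fp)^d=0$. The left-hand sides of the other ones are equal to $F_\nu(\lambda,\gamma)=0$ at general $y$, so they vanish in $A_\fp$.
\end{proof}

\subsection{Local algebraicity}

We can now put the pieces together.

\begin{theorem}
\label{main}
Let $S$ be a base of type {\rm (B1)} or {\rm (B2)}, and let $f:X\to S$ be a holomorphic map satisfying {\rm (H)}. Then, for every $x\in X$, the germ $(X,x)$ is algebraic over $R_{f(x)}$.
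\end{theorem}

\begin{proof}
We argue by induction on $\dim_xX$. Let $k$ be given by Proposition \ref{trivial}. If $x\notin Z$, which is the case when $\dim_xX=0$, then $L_k$ is generated by $1$. Otherwise $\dim_xZ_k<\dim_xX$. The space $Z_k$ is proper over $S$ by \eqref{Z} and (H), so it also satisfies (H). Hence $(Z_k,x)$ is algebraic over $R$. By Lemma \ref{coordinates}, we may assume in both cases that $L_k$ is generated by Nash functions $\ell_j$. The change of coordinates does not affect the conclusion of Proposition \ref{trivial}.

Let $g_1,\dots,g_r$ generate $J$. We write down three groups of identities in $\cO$.
\begin{enumerate}
\item Since $J\subset L_k$, we have $g_i=\sum_jh_{ij}\ell_j$ for some $h_{ij}$.
\item For each member $(\rho_i)$ of a finite generating set of the relations among the $g_i$, we have $\sum_i\rho_ig_i=0$.
\item Let $\fp$ be a minimal prime of $A$ such that the corresponding component $Y$ of $X_{\mathrm{red}}$ lies in $\Supp\cT^1$. By (H), $Y$ is proper over $S$. Write the solution given by Proposition \ref{meromorphic} as $\zeta/\delta$, where $\zeta$ has entries in $\cO$ and the class of $\delta\in\cO$ is not in $\fp$. For each equation $G$ of $(E_Y)$, we have
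$$
\delta'\,\delta^{\deg G}\,G(\zeta/\delta)=\sum_im_{G,i}\,g_i
$$
for some $m_{G,i}\in\cO$ and some $\delta'\in\cO$ whose class is not in $\fp$.
\end{enumerate}
Regard all the $g_i$, $h_{ij}$, $\rho_i$, $\zeta$, $\delta$, $\delta'$ and $m_{G,i}$ as unknowns. We get a finite polynomial system with coefficients in $\cN_N$, together with a solution in $\cO$. Apply Lemma \ref{ploski}, and mark with a tilde the entries of the Nash solution. Let
$$
\cX=\{\tilde g_1=\dots=\tilde g_r=0\}\subset S\times\C^N\times\C^M .
$$
This germ is algebraic over $R$. Put $t=w-\omega(u,z)$. Then $(u,z,t)$ is a holomorphic coordinate system, and the fiber $\{t=0\}$ of $\cX$ is $X$.

By (2), the relations among the $g_i$ lift, so $t$ is flat and $\cX$ is a deformation of $(X,x)$. By (1), its ideal is contained in $L_k\cO\{t\}$. Let us check that it is generically trivial. On a component which does not lie in $\Supp\cT^1$, the sheaf $\cT^1$ vanishes at general points. Let $Y_\fp$ be a branch of any other component, and let $y\in Y_\fp$ be general and close to $x$. Then $\tilde\delta$ and $\tilde\delta'$ are units of $\cO_{\cX,y}$. By (3), $\tilde\zeta/\tilde\delta$ is a solution of $(E_Y)$ in this ring. It extends $\Phi_{y,q}$, so $(\cX,y)$ is trivial by Proposition \ref{rigid}.

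Proposition \ref{trivial} now shows that $\cX$ is isomorphic over $S$ to $(X,x)\times(\C^M,0)$. We conclude by Lemma \ref{cancel}.
\end{proof}

For proper maps the target may be singular.

\begin{corollary}
\label{proper}
Let $f:X\to S$ be a proper holomorphic map between arbitrary complex spaces, and let $x\in X$. Then there exist a neighborhood $S'$ of $f(x)$, a closed subspace $W\subset S'\times\PP^N$, and an isomorphism over $S$ from a neighborhood of $x$ onto an open subset of $W$.
\end{corollary}

\begin{proof}
After shrinking $S$, embed it as a closed subspace of an open subset of $\C^p$. The composite map is still proper, so Theorem \ref{main} applies with a base of type (B1). Take an affine model $V$, given by finitely many equations in $R[z_1,\dots,z_N]$. Their homogenizations define the required subspace of $S'\times\PP^N$.
\end{proof}

\section{Three classical cases}
\label{examples}

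\subsection{Isolated singularities}

Let $p=0$ and let $x$ be an isolated singular point of a space of positive dimension. After shrinking $X$, the support of $\cT^1$ is contained in $\{x\}$, so (H) holds. No component lies in this support, and the $Z_k$ are artinian. Slices play no role, and Proposition \ref{trivial} is a form of finite determinacy. We recover the theorem of \cite{Tougeron} and \cite[Theorem 3.8]{Artin69}.

\subsection{Families of isolated singularities}

Let $S$ be of type (B1). Assume that $x$ is isolated in its fiber of $\Supp\cT^1\to S$. After shrinking $X$ and $S$, this map is finite, so (H) holds. When $f$ is a flat family of isolated singularities, the conclusion also follows from the algebraicity of the versal deformation \cite{Elkik}. Theorem \ref{main} replaces finiteness with properness and dispenses with flatness.

\subsection{Whitney's surface}
\label{whitney}

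Let $\chi$ be a transcendental germ of holomorphic function with $\chi(0)=4$. Whitney \cite{Whitney} proved that the surface
$$
z_1z_2\,(z_2-z_1)\,\big(z_2-(3+z_3)z_1\big)\,\big(z_2-\chi(z_3)z_1\big)=0
$$
is not algebraic at the origin. So (H) cannot be omitted. Here $\Supp\cT^1$ is a disk in the $z_3$-axis. The slices of a large infinitesimal neighborhood of this disk determine the two cross-ratios $3+z_3$ and $\chi(z_3)$, and it is Proposition \ref{Sigma} that fails.

\section{Compact complex spaces}
\label{compactsection}

\subsection{Singularities}

We first take $p=0$.

\begin{theorem}
\label{compact}
Let $X$ be a complex space. Assume that its singular locus is compact, or that all its irreducible components are compact. Then $X$ is locally algebraic.
\end{theorem}

\begin{proof}
In the first case (H) holds, and Theorem \ref{main} applies. In the second case, let $x\in X$ and let $\mathcal K$ be the ideal sheaf of the union of the components through $x$. For large $k$, the compact subspace defined by $\mathcal K^k$ coincides with $X$ near $x$. This reduces the statement to the first case.
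\end{proof}

An affine scheme of finite type over $\C$ is open in a projective one. So we have

\begin{corollary}
A germ of complex space is isomorphic to a germ of a compact complex space if and only if it is algebraic. In particular, the singularity of subsection {\rm\ref{whitney}} does not occur on any compact complex space.
\end{corollary}

By the theorem of Fujiki \cite{Fujiki78}, \cite{Fujiki82}, the irreducible components of the Douady space of a compact K\"ahler manifold are compact. Hence

\begin{corollary}
The Douady space of a compact K\"ahler manifold, with its possibly non-reduced structure, is locally algebraic.
\end{corollary}

\subsection{Maps, subspaces and sheaves}

A base of type (B2) allows us to carry along additional structures, by encoding them in nilpotent functions.

\begin{theorem}
\label{data}
Let $X$ be a compact complex space and $g:X\to\PP^p$ a holomorphic map. Let $\cF$ be a coherent sheaf on $X$, with coherent subsheaves $\cF_1,\dots,\cF_r$ and global sections $\sigma_1,\dots,\sigma_h$. Let $x\in X$.

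Then there exist a scheme $V$ of finite type over $\C$ and an isomorphism $(X,x)\simeq(V^{\mathrm{an}},v)$ under which $g$ comes from a morphism $V\to\PP^p$, and $(\cF,\cF_i,\sigma_j)$ is isomorphic to the analytification of a coherent sheaf on $V$ with subsheaves and sections.
\end{theorem}

\begin{proof}
Let $X'=\Specan(\cO_X\oplus\cF)$, where $\cF$ has square zero. The sheaves $\cF_0=\cF,\cF_1,\dots,\cF_r$ are ideals of $\cO_{X'}$, and the $\sigma_j$ are holomorphic functions on $X'$. Let
$$
X''=\Specan\Big(\cO_{X'}\oplus\bigoplus_{i=0}^r(\cO_{X'}/\cF_i)\,\tau_i\Big),\qquad\tau_i\tau_j=0 .
$$
This is a compact space over $X$. Consider the map
$$
(g,\tau,\sigma):X''\longrightarrow\PP^p\times(\PP^1)^{r+1+h},
$$
and compose it with the Segre embedding. Theorem \ref{main}, with a base of type (B2), gives a model of $(X'',x)$. We spread it out to a scheme $(V'',v)$ of finite type over $\C$. Since $\cO_{X'',x}$ is faithfully flat over $\cO_{V'',v}$, the morphism from $V''$ to projective space factors through the Segre variety near $v$. So $g$, the $\tau_i$ and the $\sigma_j$ are regular on $V''$ near $v$.

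The subspace $X'\subset X''$ is defined by $\tau=0$, so it comes from a subscheme $V'\subset V''$. The ideal $\cF_i$ is the image in $\cO_{X'}$ of the annihilator of $\tau_i$. Annihilators commute with flat extensions, so $\cF_i$ comes from an ideal $\mathcal G_i\subset\cO_{V'}$. By faithful flatness, near $v$ the ideal $\mathcal G_0$ has square zero and contains the $\mathcal G_i$ and the $\sigma_j$. Let $V\subset V'$ be defined by $\mathcal G_0$. Then $V$ and the $\cO_V$-module $\mathcal G_0$ have the required properties.
\end{proof}

Several sheaves are handled at once by taking their direct sum, and morphisms between them by taking their graphs.

\begin{corollary}
\label{subspaces}
In Theorem {\rm\ref{data}}, one may require in addition that
\begin{enumerate}
\item finitely many given closed subspaces of $X\times\PP^N$, $N\geq0$, come from closed subschemes of $V\times\PP^N$ over a neighborhood of $x$;
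\item if $X$ is reduced, finitely many given meromorphic functions on $X$ come from rational functions on $V$.
\end{enumerate}
\end{corollary}

\begin{proof}
Over a neighborhood of $x$, a closed subspace of $X\times\PP^N$ is defined by the forms of some large degree which belong to its ideal. These forms make up a coherent subsheaf of the free $\cO_X$-module on the monomials of that degree. Add this module to $\cF$, with this subsheaf and with the monomials as sections. This gives (1).

Given a meromorphic function $\theta$, add the sheaf $\cO_X+\cO_X\theta$, with the sections $1$ and $\theta$. The module of pairs $(a,b)\in\cO_{X,x}^2$ with $a=b\theta$ is then generated by pairs in $\cO_{V,v}^2$. The ideal of $\cO_{V,v}$ generated by their second components has zero annihilator, since this is true of its extension to $\cO_{X,x}$. So it contains a non-zero-divisor, and $\theta$ is rational.
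\end{proof}

\begin{remark}
Theorem \ref{data} has content even when $X$ is a manifold. It says that a holomorphic map from a compact complex manifold to $\PP^p$ is given by algebraic functions in suitable local coordinates on the source, whatever its critical locus.
\end{remark}

\begin{remark}
For a map between two arbitrary compact spaces, Corollary \ref{proper} gives a model which is algebraic over the analytic local ring of the target. We do not claim that source, target and map can be made algebraic over $\C$ simultaneously. This does follow from the above when the target is projective, or when the source is a closed subspace of the product of the target with $\PP^N$.
\end{remark}

\subsection{Pairs}

We end with the form in which the result can be used in birational geometry.

\begin{corollary}
Let $X$ be a normal compact complex space and $\Delta$ a $\mathbb Q$-divisor on $X$. Near each point, $(X,\Delta)$ is isomorphic to the analytification of a pair $(V,\Delta_V)$ formed by a normal algebraic variety and a $\mathbb Q$-divisor. If $(X,\Delta)$ is klt, respectively log canonical, then $(V,\Delta_V)$ can be taken to be so.
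\end{corollary}

\begin{proof}
Apply Corollary \ref{subspaces} to the components of $\Delta$. Normality, and the invertibility of the sheaf associated with a multiple of $K_V+\Delta_V$, descend along the faithfully flat map $\cO_{V,v}\to\cO_{X,x}$. The analytification of a log resolution of $(V,\Delta_V)$ is a log resolution with the same discrepancies. It remains to shrink $V$ so that the image of every divisor with non-zero discrepancy on this resolution contains $v$.
\end{proof}

So every statement about algebraic klt or log canonical singularities which depends only on the analytic germ is valid on all compact complex spaces. In particular, the local algebraicity assumption of \cite[Theorem C]{CGGN} is automatic, for a reason which involves neither the K\"ahler condition nor the canonical class.

\end{document}
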